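\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}{Definition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Eigenvalue sets of Schr\"odinger operators with complex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\ge2$ and $q>(d+1)/2$ we determine, up to an arbitrarily small change of $q$, which subsets of $\C\setminus[0,\infty)$ consist of eigenvalues of $-\Delta+V$ for some complex $V\in L^q(\R^d)$. The sets may accumulate anywhere on the essential spectrum and at infinity. The first half of the result is a family of Lieb--Thirring type inequalities, one for each finite set of eigenvalues. The second half says that this family is complete: any set that satisfies it is realized, with every eigenvalue exactly at its prescribed position. For $q>d/2+1$ the condition reduces to counting points in discs. As a consequence, Frank's exponents for the accumulation of eigenvalues are optimal.
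\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $H_V=-\Delta+V$ with $V\in L^q(\R^d)$, $d\ge2$ and $d/2<q<\infty$. For real $V$ the Lieb--Thirring inequality gives $\sum|z_j|^{q-d/2}<\infty$ for the negative eigenvalues, and widely separated wells show that this is the only restriction on their size. We ask for the corresponding statement for complex $V$: \emph{which subsets of $\C\setminus[0,\infty)$ can lie in the discrete spectrum $\sigma_{\rm d}(H_V)$?}

Put $q_d=(d+1)/2$ and $\delta(z)=\dist(z,[0,\infty))$. For $q\le q_d$ the eigenvalues are bounded \cite{F1} and obey a Blaschke type condition \cite{FS}. We study the long-range case $q>q_d$. There Frank \cite{F3} proved that $|z|^{1/2}\delta(z)^{q-q_d}\lesssim\|V\|_{L^q}^q$ for every eigenvalue, and that the eigenvalues in a bounded set satisfy
\begin{equation}\label{frank}
\sum_j\delta(z_j)^\beta<\infty\qquad\text{for }\beta>\min(2q-d,q).
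\end{equation}
Other necessary conditions were found in \cite{FLLS,DHK}.

Less is known about sufficient conditions. B\"ogli \cite{B} showed for $q>d$ that eigenvalues can accumulate at every point of $[0,\infty)$. B\"ogli and Cuenin \cite{BC} extended this to $q>q_d$ when they disproved the Laptev--Safronov conjecture. The result closest to ours is due to Cuenin \cite[Theorem 1]{C}. For $q>d$ he builds a sparse potential with eigenvalues exponentially close to a given sequence $(\zeta_n)$ near the positive axis; at energies of order one his hypothesis is $\sum\delta(\zeta_n)^{q-d}|\log\delta(\zeta_n)|^d<\infty$. All three constructions spend one bump on each eigenvalue. Step potentials have many eigenvalues, and they show that the bounds of \cite{FLLS,DHK} are essentially optimal \cite{BS,BPS,BP}, but these eigenvalues cannot be placed at will. Cuenin and Frank \cite[Question 3]{CF} asked whether the bounds of \cite{FS,F3} are sharp and whether more bounds of that kind exist.

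\subsection{A complete system of Lieb--Thirring inequalities}
We use the variable $k=\sqrt z$ in the upper half plane $\HH$. Let $\tau(k)=|k|\im k$, so that $\tau(k)\asymp\delta(k^2)$, and set
\[
\Phi_q^{(1)}=|k|^{d-2}\tau^{1-q},\qquad
\Phi_q^{(2)}=|k|^{-2}\tau^{d+1-2q},\qquad
\Phi_q=\min(\Phi_q^{(1)},\Phi_q^{(2)}).
\]
For a dyadic interval $I=2^j[m,m+1)$ let $S(I)=I\times(0,|I|]\subset\HH$. Let $k_I$ be the midpoint of the top side of $S(I)$ and write $\Phi_q(I)=\Phi_q(k_I)$. For $F\subset\HH$ let $\T(F)$ be the set of dyadic $I$ such that $S(I)$ meets $F$.

\begin{definition}
A family $Z$ in $\C\setminus[0,\infty)$ is \emph{$q$-admissible} if there is a constant $A$ such that every finite subfamily $F$ of $\sqrt Z$ satisfies
\begin{equation}\label{adm}
\sum_{k\in F}\im k\le\sum_{I\in\T(F)}|I|\,\lfloor A\,\Phi_q(I)\rfloor .
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $d\ge2$ and $q_d<q<p<\infty$.
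\begin{enumerate}
\item[a)] If $V\in L^q(\R^d)$, then the eigenvalues of $H_V$ in $\C\setminus[0,\infty)$, repeated according to algebraic multiplicity, are $p$-admissible. The constant $A$ depends only on $d,p,q$ and a bound for $\|V\|_{L^q}$.
\item[b)] If $Z\subset\C\setminus[0,\infty)$ is a $q$-admissible set, then there is $V\in L^p(\R^d)\cap L^\infty(\R^d)$ with $Z\subset\sigma_{\rm d}(H_V)$.
\end{enumerate}
In particular, for $r>q_d$, a set $Z$ consists of eigenvalues of a potential in $\bigcup_{q_d<p<r}L^p$ if and only if it is $q$-admissible for some $q\in(q_d,r)$.
\end{theorem}

\begin{remark}
(i) Conditions like \eqref{adm} go back to Korenblum's work on zeros of holomorphic functions \cite{K}; see also \cite{HK}. The majorants $\Phi_q^{(1)}$ and $\Phi_q^{(2)}$ are two known Schatten bounds for the Birman--Schwinger operator. Thus these two bounds account for all restrictions on the eigenvalues, up to the endpoint exponent. The integer part in \eqref{adm} encodes Frank's bound on a single eigenvalue.

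(ii) Every bounded set with $\sum\im\sqrt z<\infty$ is $q$-admissible for all $q>q_d$, however tightly it clusters.

(iii) We do not decide the endpoint $p=q$. Part b) concerns sets, so it prescribes no multiplicities. It does not exclude further eigenvalues, and unlike \cite{C} it gives no pointwise decay rate for $V$.
\end{remark}

\subsection{Counting in discs and accumulation rates}

\begin{corollary}\label{discs}
Let $d\ge2$ and $r>d/2+1$. A set $Z\subset\C\setminus[0,\infty)$ consists of eigenvalues of a potential in $\bigcup_{q_d<p<r}L^p$ if and only if there are $q\in(q_d,r)$ and $C$ such that
\begin{equation}\label{box}
\#\{\zeta\in Z:|\zeta-z|<\tfrac12\delta(z)\}\le
C\min\Big(\frac{|z|^{d/2-1}}{\delta(z)^{q-1}},\frac1{|z|\,\delta(z)^{2q-d-1}}\Big)
\end{equation}
for all $z\notin[0,\infty)$. The condition is sufficient for every $r>q_d$.
\end{corollary}

By (ii) above, \eqref{box} is not necessary when $r\le d/2+1$.

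\begin{corollary}\label{rate}
Let $d\ge2$, $p>q_d$ and $\beta<\min(2p-d,p)$. There is $V\in L^p\cap L^\infty$ such that $\sum\delta(z_j)^\beta=\infty$, where the sum runs over the eigenvalues in any neighborhood of any point of $(0,\infty)$. Hence the exponent in \eqref{frank} is optimal.
\end{corollary}

\subsection{Many eigenvalues from one bump}
The main work lies in part b). A single bump has to carry nearly as many eigenvalues as its norm allows, all at prescribed positions. Our bump is modeled on a laser. An imaginary potential on a tube of length $L$ amplifies passing waves by a large power of $L$. The tube is a widened version of the one in \cite{BC}, and it accounts for almost all of the norm. On one side of it we place $M+1$ weak point-like scatterers, called \emph{ports}. On the other side we place a weak mirror, which returns the wave emitted by each port with a prescribed dependence on the frequency.

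Two difficulties arise. The first is that all ports share the mirror, and the part of it meant for one port couples any two ports that lie symmetrically about that one. We therefore put the ports on a set without three-term progressions. Such sets serve a similar purpose in fast matrix multiplication \cite{CW}. The second is that clusters of eigenvalues are exponentially unstable, while our errors are only polynomially small. We keep the matrix of couplings close to a multiple of a nilpotent matrix with a single Jordan block. There the coefficients of the characteristic polynomial can be adjusted at polynomial cost, as in pole placement in control theory, and Brouwer's theorem removes the errors.

\subsection*{Notation}
We write $\gamma=q-d/2>1/2$, $\nu=(d-1)/2$ and $\langle x\rangle=1+|x|$. The Schatten norms are $\|\cdot\|_r$. The free resolvent $R_0(k)=(-\Delta-k^2)^{-1}$ has kernel $G_0(x-y)$; for real $k$ we take the limit from $\HH$. The notation $a\lesssim b$ means $a\le Cb$, with $C$ depending on the parameters that are fixed in the context. A quantity is $O(L^{-\infty})$ if it is $O(L^{-j})$ for every $j$.

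\section{Definitions and preliminaries}

\subsection{The majorant}
Since $|k|^2\ge\tau$, we have
\begin{equation}\label{compare}
\Phi_q^{(2)}\le\tau^{-2\gamma}\le(\Phi_q^{(1)})^2.
\end{equation}
Consequently
\begin{equation}\label{active}
\Phi_q^{(2)}\gtrsim1\quad\Longrightarrow\quad
\tau\lesssim1,\quad\Phi_q\gtrsim1,\quad\tau\le|k|^2\lesssim\tau^{1-2\gamma}.
\end{equation}
If $k\in S(I)$, then $\Phi_q^{(2)}(k)\gtrsim\Phi_q^{(2)}(I)$. For $I'\supset I$ we have $|k_{I'}|\asymp\max(|k_I|,|I'|)$. Hence $\Phi_q(I')\to0$ as $I'$ grows, and summing geometric series gives
\begin{equation}\label{ancestors}
\sum_{I'\supset I}|I'|\Phi_q(I')\lesssim|I|\Phi_q(I)\qquad\text{if }|I|\gtrsim|k_I|\text{ or if }\gamma>1.
\end{equation}
The Whitney boxes $Q(I)=I\times(|I|/2,|I|]$ partition $\HH$.

\begin{proof}[Proof of Corollaries \ref{discs} and \ref{rate}, given Theorem \ref{main}]
The function $\Phi_q$ changes by a bounded factor over a bounded hyperbolic distance. So \eqref{box} is equivalent to $\#(\sqrt Z\cap Q(I))\le A\Phi_q(I)$ for all $I$. This implies \eqref{adm}, because the left side is an integer. Conversely, if $F\subset Q(I)$, then $\T(F)$ contains only intervals $I'\supset I$. For $\gamma>1$, \eqref{adm} and \eqref{ancestors} therefore imply \eqref{box}. This proves Corollary \ref{discs}.

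For Corollary \ref{rate} choose $q\in(q_d,p)$ with $\beta\le\min(2q-d,q)$, and put $\lfloor\Phi_q(I)\rfloor$ distinct points in every $Q(I)$. Near any positive energy this gives $\gtrsim2^{j\min(2q-d,q)}$ points with $\delta\asymp2^{-j}$, for all large $j$.
\end{proof}

\subsection{Thin sets}
The \emph{mass} of $F\subset\HH$ is $\mu(F)=\sum_{k\in F}\im k$. In the next definition $\ell>0$ is arbitrary, and the dyadic intervals are replaced by the intervals $2^{-j}\ell[m,m+1)$, $j\ge0$.

\begin{definition}
Let $F\subset\R\times(0,\ell]$ be finite and $|I|=\ell$. The \emph{weight} of $F$ over $I$ is
\[
\mu(F\cap S(I))+\sum_{I'\in\T(F),\,I'\subset I}|I'|.
\]
We call $F$ \emph{$\ell$-thin} if all these weights are at most $10\ell$.
\end{definition}

Fix $\kappa=1/(256d)$ and put $J_a=[1-a\kappa,1+a\kappa]$. The following result, proved in Section \ref{sec:bump}, supplies the bumps.

\begin{proposition}\label{bump}
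For $0<\eps<1/2$ there is $L_0$ with the following property. Let $L\ge L_0$ and $2\le M\le L^{d-1-\eps}$. Let $F\subset J_{1/4}\times(0,1/L]$ be a union of $M$ sets that are $1/L$-thin. Then there is a compactly supported $V$ with
\begin{equation}\label{size}
\|V\|_{L^\infty}\le L^{-1+\eps},\qquad\|V\|_{L^1}\le L^{\nu+\eps}M^{1/2},
\end{equation}
such that $k^2\in\sigma_{\rm d}(H_V)$ for every $k\in F$.
\end{proposition}

\subsection{Function algebras}
Let $s=d+1$. Let $\A$ be the Banach algebra of functions $\int e^{ikt}\,d\mathfrak m(t)$ on $\R$, normed by $\int\langle t\rangle^s\,d|\mathfrak m|$. Then $H^{s+1}(\R)\subset\A\subset C^s(\R)$. The subalgebra $\A_+$ corresponds to measures on $[0,\infty)$. It consists of the elements of $\A$ that extend to bounded holomorphic functions on $\HH$.

For a closed rectangle $\Omega=J\times[0,h]$, let $\B(\Omega)$ be the Banach algebra of continuous functions on $\Omega$ that are holomorphic inside and agree on $J$ with an element of $\A$. Its norm is the larger of the supremum norm and the quotient norm of $\A|_J$. The norm of a vector or matrix over these algebras is the sum of the norms of its entries.

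An \emph{arrow matrix} is a symmetric matrix $(Y_{mm'})_{m,m'=0}^M$ that vanishes outside the diagonal, the zeroth row and the zeroth column. Its free entries are indexed by the pairs $e=(m,m)$ and $e=(0,m)$, which we call \emph{edges}.

\section{Determinant bounds}

In this section we prove Theorem \ref{main} a). The use of regularized determinants follows \cite{BGK,DHK,FS,F3}. We write $k=x+iy$ and omit the subscript $q$ on $\Phi$.

\subsection{Merging two determinants}
The operator $BS(k)=|V|^{1/2}R_0(k)V|V|^{-1/2}$ satisfies
\[
\|BS(k)\|_q^q\lesssim\Phi^{(1)}(k),\qquad\|BS(k)\|_{2q}^{2q}\lesssim\Phi^{(2)}(k).
\]
The second bound is \cite[Proposition 2.1]{F3}. The first follows from the Kato--Seiler--Simon inequality \cite[Theorem 4.1]{Si} and $\int|\xi^2-k^2|^{-q}d\xi\lesssim\Phi^{(1)}(k)$.

For $i=1,2$ let $u_i=\log|\det_{\lceil iq\rceil}(I+BS)|$. Then $u_i\le C\Phi^{(i)}$ and $\Delta u_i=2\pi\mathfrak n$, where $\mathfrak n$ counts the square roots of the eigenvalues with algebraic multiplicity \cite[Sections 3 and 4]{F3}. The difference $u_1-u_2$ is a linear combination of the functions $\re\operatorname{Tr}BS^j$ with $q\le j<2q$. It is therefore harmonic and $O(\Phi^{(1)}+\Phi^{(2)})$. Choose $c_1\in(0,1/4)$ so that $\|BS\|\le1/2$ where $\Phi^{(2)}\le4c_1$. In that region $u_2$ is harmonic and $O(\Phi^{(2)})$, and $\Phi=\Phi^{(2)}$ by \eqref{compare}.

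Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Set
\[
u=\chi(\Phi^{(2)}/c_1)\,u_2+\chi(\Phi^{(2)}/\Phi^{(1)})\,(u_1-u_2).
\]
By \eqref{compare} the first cutoff equals one on the support of the second. Interior gradient estimates for harmonic functions give
\begin{equation}\label{u}
u\le C\Phi,\qquad\Delta u=2\pi\mathfrak n+O(y^{-2}\Phi),\qquad u=0\text{ where }\Phi^{(2)}\le c_1.
\end{equation}

\subsection{Proof of Theorem \ref{main} a)}
Let $c_0$ be much smaller than $c_1$. The maximal dyadic intervals $I_0$ with $\Phi^{(2)}(I_0)\ge c_0$ are disjoint and satisfy $\Phi^{(2)}(I_0)\asymp c_0$. Their squares $S(I_0)$ cover $\supp\mathfrak n$. For $I\subset I_0$, \eqref{active} gives $\Phi(I)\gtrsim1$ and $\tau(k_I)\lesssim|I|/|I_0|$. Hence
\[
\Phi_p(I)\gtrsim(|I_0|/|I|)^{p-q}\Phi(I)\gtrsim1,
\]
and the integer parts in \eqref{adm} are harmless for large $A$. It thus suffices to prove, for a finite nonempty subfamily $F$ in $S(I_0)$, that
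\begin{equation}\label{goal}
\mu(F)\lesssim\sum_{I\in\T(F),\,I\subset I_0}|I|\,(|I_0|/|I|)^{p-q}\,\Phi(I).
\end{equation}

Translate and dilate the coordinates so that $I_0=[-1/2,1/2)$. By the choice of $c_0$, $u$ vanishes for $|x|\le2$, $y\ge1$. Let $\varrho(t)=\min(1,\dist(t,F))$ for $t\in\R$. Let $h_1$ be the Poisson integral of $c\varrho^{1+\eps}$, where $\eps,c>0$ are small. Define
\[
h=(\cos x\sinh y-h_1)_+\quad\text{for }|x|<\pi/2,\qquad h=0\quad\text{otherwise}.
\]
This function is subharmonic in $\HH$ and vanishes near $\R$. For $k\in F$ we have $\varrho(t)\le\min(1,|t-k|)$, so $h_1(k)\le C_\eps cy$. Thus $h\ge y/2$ on $F$ if $c$ is small.

If $h(x+iy)>0$ and $y\le2$, then $y\gtrsim\varrho(x)^{1+\eps}$. Indeed, either $y\ge\varrho(x)/2$, or $\varrho\ge\varrho(x)/2$ on $[x-y,x+y]$, and in the second case $y\gtrsim h_1\gtrsim\varrho(x)^{1+\eps}$. Moreover $\Delta h(Q(I))\lesssim|I|$ for $|I|\le1$, because $0\le h\lesssim y$ for $y\le2$.

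The supports of $u$ and $h$ meet in a compact subset of $\HH$, so $\int h\Delta u=\int u\Delta h$. By \eqref{u},
\[
\mu(F)\lesssim\sum|I|\Phi(I),
\]
where the sum runs over the $I$ with $|I|\le1$ for which $Q(I)$ meets $\supp h$. Each such $I$ lies within $C|I|^{1/(1+\eps)}$ of a point of $F$. So there is $I'\in\T(F)$, $I'\subset I_0$, with $|I'|^{1+\eps}\asymp|I|$ and $\dist(I,I')\lesssim|I'|$. The intervals $I$ that lead to a given $I'$ have total length $O(|I'|)$. They satisfy
\[
\Phi(I)\lesssim(|I'|/|I|)^{C}\Phi(I')\lesssim|I'|^{-C\eps}\Phi(I'),\qquad C=C(d,q).
\]
Taking $C\eps\le p-q$ proves \eqref{goal}.\qed

\section{From bumps to sparse potentials}

We now deduce Theorem \ref{main} b) from Proposition \ref{bump}.

\subsection{Exact gluing}
In \cite{B,C} the eigenvalues move slightly when distant bumps are added. We show that a small correction moves them back.

\begin{lemma}\label{glue}
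Let $V_1,V_2,\dots$ be uniformly bounded and compactly supported, with $\sum\|V_j\|_{L^p}^p<\infty$. Let $Z_j\subset\sigma_{\rm d}(H_{V_j})$ be finite. Then $\bigcup Z_j\subset\sigma_{\rm d}(H_V)$ for some $V\in L^p\cap L^\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $V$ be bounded and compactly supported, with distinct eigenvalues $k_1^2,\dots,k_n^2$, $k_j\in\HH$. Let $E_j$ be the span of the products of two eigenfunctions for $k_j^2$, restricted to the exterior of a large ball. We claim that the sum of the $E_j$ is direct.

Each eigenfunction satisfies $\psi=-R_0(k_j)V\psi$. The asymptotic formula for the Hankel function $H^{(1)}$ holds for arguments in $(-\pi,2\pi)$. Hence, for a unit vector $\omega$, the function $e^{-ik_jr}\psi(r\omega)$ is bounded and holomorphic for $|r|>R$, $|\arg r|<\pi$. A nontrivial linear relation would give, for some $\omega$, an identity $\sum e^{2ik_jr}a_j(r)=0$ with bounded holomorphic $a_j\not\equiv0$. Along a generic ray one of the exponentials dominates the others, so its coefficient decays exponentially. As a function of $\sqrt r$, this coefficient is bounded in a half plane and has Gaussian decay along a nontangential ray. It must vanish identically, which proves the claim.

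Let $(\psi_a)$ be a basis of $\ker(H_V-k_j^2)$. By unique continuation there are exterior points $x_b$ with $\det(\psi_a(x_b))\ne0$. By the claim there is $U_j\in C_c^\infty$ such that $\int U_jf=\sum_bf(x_b)$ for $f\in E_j$, and $\int U_jf=0$ for $f\in E_i$, $i\ne j$. The matrix $A_j=(\int U_j\psi_a\psi_{a'})$ is then invertible.

The range of $H_V-k_j^2$ is $\{f:\int f\psi_a=0\text{ for all }a\}$. So the Lyapunov--Schmidt reduction of $H_V+\sum w_iU_i-k_j^2$ is the matrix $w_jA_j+O(|w|^2)$. If $w\ne0$ is small and $|w_j|=\max_i|w_i|$, it follows that $k_j^2$ is not an eigenvalue of $H_V+\sum w_iU_i$.

\emph{Step 2.} Let $Z=Z_1\cup Z_2$. For $i=1,2$ apply Step 1 to $V_i$ and $Z\cap\sigma_{\rm d}(H_{V_i})$. This gives functions $U_{i,z}$; we set $U_{i,z}=0$ for the other $z\in Z$. Put $V_i(w)=V_i+\sum_zw_zU_{i,z}$ for $w\in\C^Z$. Let $D(z,V)=\det_d(I+\mathbf1_BR_0(\sqrt z)V)$, where $B$ is any bounded set containing $\supp V$. By Step 1 the holomorphic map
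\[
w\mapsto\big(D(z,V_1(w))\,D(z,V_2(w))\big)_{z\in Z}
\]
has an isolated zero at the origin. It is the locally uniform limit, as $|a|\to\infty$, of the maps $w\mapsto(D(z,V_1(w)+V_2(w)(\cdot-a)))_{z\in Z}$. This is because the off-diagonal blocks tend to zero in the Hilbert--Schmidt norm. By Hurwitz's theorem these maps have zeros $w(a)\to0$.

\emph{Step 3.} Add the bumps one at a time, using Step 2. Choose the translations so that the bumps are disjoint and the $j$th correction has norm at most $2^{-j}$ in $L^p\cap L^\infty$. The potentials converge in $L^p$ to a bounded $V$. The operators then converge in norm as maps $H^1\to H^{-1}$. Since invertibility is an open condition, every point of $\bigcup Z_j$ is an eigenvalue of $H_V$.
\end{proof}

\subsection{Proof of Theorem \ref{main} b)}
Fix $\eps\in(0,1/2)$ with $2\gamma(p+1)\eps<p-q$, and let $L_0$ be as in Proposition \ref{bump}. By \eqref{adm} each Whitney box contains finitely many points of $\sqrt Z$, so $Z$ is countable.

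\emph{Step 1: Assigning points to intervals.} Put $c(I)=|I|\lfloor A\Phi_q(I)\rfloor$. We claim that each $k\in\sqrt Z$ can be assigned to an interval $I(k)$ with $k\in S(I(k))$, in such a way that each $I$ receives mass at most $2c(I)$. Every point lies in only finitely many $S(I)$ with $c(I)>0$. By a diagonal argument we may therefore assume that $Z$ is finite.

Go through the intervals in order of increasing length. Give unassigned points of $S(I)$ to $I$, one at a time, as long as there are any and the mass already given to $I$ is less than $c(I)$. Then $I$ receives mass at most $2c(I)$. Call $I$ \emph{full} if an unassigned point remains in $S(I)$ after its turn. A full interval has received mass at least $c(I)$.

Suppose that some point is never assigned. Let $\mathcal F$ be the set of $I$ such that all $I'\supset I$ are full. Let $F$ consist of the points that are never assigned and those assigned to members of $\mathcal F$. Then $\T(F)\subset\mathcal F$ and $\mu(F)>\sum_{I\in\mathcal F}c(I)$. This contradicts \eqref{adm} and proves the claim.

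\emph{Step 2: Sorting by energy and scale.} Replacing $V$ by $\overline V$ replaces $k$ by $-\overline k$, so we only describe the treatment of the points with $\re k\ge0$. For $x\in(1+\kappa/4)^{\Z}$ let $\ell_x$ be the largest power of two with $x/\ell_x\ge L_0$. For $\re k>0$ choose $x$ with $\re k\in xJ_{1/4}$. Call $k$ \emph{sectorial} if $\im k>\ell_x$ or $\re k=0$.

Sectorial points have $\im k\gtrsim|k|$. By \eqref{adm} and \eqref{ancestors}, there are $O(2^{-2j\gamma})$ of them with $|k|\asymp2^j$, and in particular none for large $j$. Each gets its own bump. For $|k|=1$ take $\psi=\exp(\chi\log G_0)$, where $\chi$ is smooth, vanishes near $0$ and equals one outside the unit ball. This makes sense because the radial function $G_0$ has no zeros. The potential $k^2+\Delta\psi/\psi$ has the eigenvalue $k^2$. After scaling, these bumps are uniformly bounded, and their contribution to $\sum\|V_j\|_{L^p}^p$ is $\lesssim\sum_{j\le C}2^{2j(p-q)}<\infty$.

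Attach every other point to the pair $(x,\ell)$ with $\ell=\min(|I(k)|,\ell_x)$. For a pair we write $L=x/\ell\ge L_0$, $\tau=x\ell$ and $\Phi=\Phi_q(x+i\ell)$. By Step 1, and by \eqref{ancestors} when $\ell=\ell_x$, the attached points have mass $O(\ell\Phi)$ over each dyadic interval of length $\ell$. All pairs that occur satisfy $\Phi_q^{(2)}(x+i\ell)\gtrsim1$. This remains true when $\ell$ is decreased, so \eqref{active} applies to all pairs below.

\emph{Step 3: Finite sets of controlled weight.} The set attached to $(x,\ell)$ has finite mass. Split it into finite sets $F^0,F^1,\dots$ with $\mu(F^i)\le2^{-i}\ell$ for $i\ge1$, and move $F^i$ to the pair $(x,2^{-i}\ell)$. Each pair now carries a finite set $F$, with mass $O(\ell(\Phi+\log L))$ over each interval of length $\ell$.

For this $F$, call a dyadic interval of length $2^{-j}\ell$ \emph{light} if $j=0$ or $\mu(F\cap S(I))\le j^2|I|$, and \emph{heavy} otherwise. Move each $k\in F$ to the pair $(x,|I|)$, where $I$ is the smallest light interval with $k\in S(I)$. All smaller $I'$ with $k\in S(I')$ are heavy. The heavy intervals inside $I$ have total length at most $\sum_{i\ge1}i^{-2}\mu(F\cap S(I))$. Hence the points moved to $I$ have weight at most $|I|+3\mu(F\cap S(I))$, which is $O(j^2|I|)$ for $j\ge1$. A pair receives points from $O(\log L)$ other pairs, each with $j\lesssim\log L$. So after this second move each pair carries a finite set whose weights are $O(\ell\Phi\log^3L)$.

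\emph{Step 4: Thin sets.} Order the points over an interval of length $\ell$ by their real parts. Cut them into consecutive groups that are maximal subject to having weight at most $10\ell$. One point adds at most $3\ell$ to a weight, so all groups but the last have weight more than $7\ell$. An interval that is counted for a group and also for an earlier group contains the real part of the first point of the later one. Thus the weights of the groups add up to at most the total weight plus $2\ell$ per group. It follows that the set carried by $(x,\ell)$ is a union of $M\lesssim\Phi\log^3L$ sets that are $\ell$-thin.

\emph{Step 5: Summation.} Divide these $M$ sets into as few batches of size at most $L^{d-1-\eps}$ as possible, adding an empty set to a batch of size one. Apply Proposition \ref{bump} to each batch, dilated by $1/x$. Replace each resulting potential $V$ by $x^2V(x\,\cdot)$. These bumps are bounded by $\tau L^\eps$. By \eqref{size}, the $p$th powers of their $L^p$ norms add up to
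\[
\lesssim x^{2p-d}L^{q_d-p+p\eps}\big(M^{1/2}+ML^{-\nu+\eps/2}\big)\lesssim\tau^{p-q}L^{(p+1)\eps}.
\]
Here we used $L=x^2/\tau$, together with $\Phi\le\Phi_q^{(2)}$ in the first term and $\Phi\le\Phi_q^{(1)}$ in the second. By \eqref{active} we have $\tau\lesssim1$ and $L\lesssim\tau^{-2\gamma}$, and there are $O(\langle j\rangle)$ pairs with $\tau\asymp2^{-j}$. By the choice of $\eps$ the bumps are uniformly bounded and the sum over all pairs converges. Lemma \ref{glue} completes the proof.\qed

\section{Construction of the bumps}\label{sec:bump}

Throughout this section $L$ is large and $\Omega=J_5\times[0,2L^{-1/2}]$. We first show that an arrow matrix with a suitable time delay can be realized approximately by a potential.

\begin{proposition}\label{realize}
Let $0<\eps<1/2$, $N\ge1$, $L\ge L_0(\eps,N)$ and $2\le M\le L^{d-1-\eps}$. Let $\mathcal K$ be a compact set of arrow matrices $Y$ over $e^{10ikL}\A_+$ with $\|Y\|\le L^N$. For $Y\in\mathcal K$ there are a compactly supported potential $V$ satisfying \eqref{size} and a matrix $E$ over $\B(\Omega)$ such that:
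\begin{enumerate}
\item[(i)] $\|E\|\le L^{-N}$, and $E$ depends continuously on $Y$;
\item[(ii)] if $\det(I-Y(I+E))$ vanishes at $k\in\Omega\cap\HH$, then $k^2\in\sigma_{\rm d}(H_V)$.
\end{enumerate}
\end{proposition}

The potential is $V=W+U+V_P$, the sum of the amplifier, the mirror and the ports. Put
\[
\eps_1=\frac\eps{4d},\qquad\rho=L^{\frac12+\eps_1}M^{\frac1{2d-2}},\qquad\theta=\rho/L,\qquad\hbar=L/\rho^2.
\]
Then $\theta^2\le L^{-2\eps_1}$ and $\hbar\le L^{-2\eps_1}$. Write $x=(x_1,x')\in\R\times\R^{d-1}$. The ports and the mirror will lie in
\[
\mathcal P=\{|x_1|\le2,\ |x'|\le2\rho\},\qquad\mathcal U=\{x_1\ge3L,\ |x'|\le\theta x_1\},
\]
respectively. On $\mathcal U$ we use the variable $v=x'/(\theta x_1)$. A large constant $K=K(d,N)$ will be fixed at the end. Exponents written $C$ are independent of $K$. Exponents written $C_K$, implicit constants and $L_0$ may depend on it.

\subsection{The amplifier}
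Let $0\le\chi_0\in C_c^\infty(1,2)$ have integral one. Let $0\le\chi_1\le1$ be smooth and compactly supported, with $\chi_1=1$ on the ball of radius $5$. Define
\[
W(x)=i\lambda\,\chi_0(x_1/L)\chi_1(x'/\rho),\qquad\lambda=KL^{-1}\log L.
\]
For large $L$ the function $2W$ satisfies \eqref{size}. Let $\chi_L$ be a smooth cutoff at scale $L$, equal to one for $|x|\le3L$ and supported in $|x|<4L$. Put $T=WR_0(k)\chi_L$.

\begin{lemma}\label{apriori}
For $k\in J_8\times[0,1]$ we have $\|(I+T)^{-1}\|_{L^2\to L^2}\le L^{C_K}$.
\end{lemma}

\begin{proof}
Choose finitely many smooth Fourier multipliers $\Pi_j,\widetilde\Pi_j$, independent of $L$, with $\sum\Pi_j=1$ and $\widetilde\Pi_j=1$ near $\supp\Pi_j$. We arrange that $\widetilde\Pi_0$ vanishes for $1/2\le|\xi|\le2$, and that every other $\widetilde\Pi_j$ has compact support in a half space $\xi\cdot\omega_j>0$, $|\omega_j|=1$. Let $T_j=WR_0\widetilde\Pi_j\chi_L$. Clearly $\|T_0\|\lesssim\lambda$.

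For $j\ne0$ take the Fourier transform in the variables orthogonal to $\omega_j$. We have $\xi^2-k^2=(\xi\cdot\omega_j-\varkappa)(\xi\cdot\omega_j+\varkappa)$ with $\varkappa$ in the closed first quadrant. The second factor is bounded away from zero on $\supp\widetilde\Pi_j$. So $R_0\widetilde\Pi_j$ becomes a convolution in $t=x\cdot\omega_j$, and its kernel is $\mathbf1_{t>0}e^{i\varkappa t}$ convolved with a uniformly Schwartz function. The kernel is bounded and decays rapidly as $t\to-\infty$.

Equip $L^2$ with the weight $e^{-A\lambda t}$, frozen at its end values for $|t|\ge4L$. The weighted norm is equivalent to the usual one up to $L^{C_K}$. By Schur's test $T_j$ has weighted norm at most $1/2$ if $A$ is a large constant. In the same way, the $m$-fold commutators of $T_j$ with $\nabla$ have weighted norm $O(\rho^{-m})$, since they only differentiate $W$ and $\chi_L$. Expanding the commutators of the inverse in the weighted norm, we see that the $m$-fold commutators of $\chi_L(I+T_j)^{-1}$ with $\nabla$ are $O(L^{C_K}\rho^{-m})$ on $L^2$. Here $C_K$ is independent of $m$. The same holds for $j=0$, with no weight.

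The symbols of $1-\widetilde\Pi_j$ and $\Pi_j$ have separated supports. Hence
\[
S_j:=(1-\widetilde\Pi_j)\chi_L(I+T_j)^{-1}\Pi_j=O(L^{-\infty}).
\]
Since $\langle x\rangle^2S_j$ is polynomially bounded, $\langle x\rangle S_j=O(L^{-\infty})$ as well. By the limiting absorption principle for $R_0$,
\[
(I+T)\sum_j(I+T_j)^{-1}\Pi_j=I+\sum_jWR_0S_j=I+O(L^{-\infty}).
\]
As $T$ is compact, the lemma follows.
\end{proof}

For $x,y\in\mathcal P\cup\mathcal U$ the Green function of $H_W$ is therefore
\[
G(x,y)=G_0(x-y)-\int G_0(x-z)\big[(I+T)^{-1}WG_0(\cdot-y)\big](z)\,dz.
\]
It is symmetric in $x,y$, holomorphic in $k$ and continuous up to the real axis. On $J_8\times[0,1]$ it satisfies
\begin{equation}\label{crude}
|G(x,y)-G_0(x-y)|\le L^{C_K}\langle x\rangle^{-\nu}\langle y\rangle^{-\nu}.
\end{equation}
Call a kernel \emph{negligible} if it equals $e^{ik(|x|+|y|)}\langle x\rangle^{-\nu}\langle y\rangle^{-\nu}$ times a function that is $O(L^{-\infty})$ together with all its $k$-derivatives, uniformly in $x,y$.

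\begin{lemma}\label{green}
For $k\in J_8$ the following hold modulo negligible kernels.
\begin{enumerate}
\item[(i)] $G(x,y)=G_0(x-y)$ if $x,y\in\mathcal P$ or $x,y\in\mathcal U$.
\item[(ii)] $G(x,y)=L^{K/(2k)}G_0(x-y)(1+\beta)$ if $x\in\mathcal U$ and $y\in\mathcal P$. Here $\beta$ and all its derivatives in $(v,L/x_1,k)$ are $O(L^{-\eps_1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y\in\mathcal P\cup\mathcal U$. We work in the slab $1/2\le\zeta_1\le5/2$, with coordinates $\zeta=(z_1/L,z'/\rho)$. The \emph{shadow} is the set of $z$ in the slab for which the segment $[y,z]$ meets $\supp W$. These segments make an angle $O(\theta)$ with the first axis, so $\zeta$ is bounded in the shadow. Let $\mathcal S$ be the class of functions of $(\zeta,k)$ each of whose derivatives is bounded by a power of $\log L$, for bounded $\zeta$ and uniformly in $y$.

Let $\partial_r$ be the derivative along rays from $y$. The vector field $L\partial_r$ is uniformly smooth in $\zeta$ and transversal to the planes $\zeta_1=\text{const}$. Put $S(z)=(2ik)^{-1}\int_{[y,z]}W$. Then $S\in\mathcal S$ and $0\le S\le(1+O(\theta^2))K\log L/(2k)$. With $G_0=G_0(z-y)$ we have $\partial_r\log G_0=ik+O(1/L)$. A direct computation gives
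\[
(H_W-k^2)(G_0e^SB)=L^{-1}G_0e^S(-2ikL\partial_r+\hbar\mathcal D)B.
\]
Here $\mathcal D$ is a differential operator in $\zeta$ with coefficients in $\mathcal S$, and $\mathcal D1=0$ outside the shadow. Put $B_0=1$ and solve $2ikL\partial_rB_{j+1}=\mathcal DB_j$ with $B_{j+1}\in\mathcal S$ supported in the shadow. Let $B$ be an asymptotic sum of $\sum\hbar^jB_j$, and put $A=e^SB\in L^{K/(2k)}\mathcal S$.

Let $\chi(\zeta_1)$ be supported in the slab and equal to one on $[3/4,9/4]$. Then
\[
(-\Delta-k^2)\big(\chi G_0(A-1)\big)=-WG_0A-[\Delta,\chi]\big(G_0(A-1)\big),
\]
up to an error $e^{ik|y|}\langle y\rangle^{-\nu}O(L^{-\infty})$. The commutator term is supported behind $W$, as seen from $y$. Apply $R_0$ to it and evaluate at $x\in\supp W$. The phase $|x-z|+|z-y|$ has $z_1$-derivative of modulus at least one, and the amplitude varies at scale $L$ in $z_1$. Integration by parts shows that the result is an error of the same size. Hence $(I+T)(WG_0A)=WG_0$ up to such an error.

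All these errors may be differentiated in $k$ after removing $e^{ik|y|}$. By Lemma \ref{apriori}, each $k$-derivative of $(I+T)^{-1}$ is polynomially bounded. So, modulo a negligible kernel,
\[
G(x,y)=G_0(x-y)-\int G_0(x-z)\,(WA)(z)\,G_0(z-y)\,dz.
\]
In case (i) the same integration by parts shows that the integral is negligible.

In case (ii) we have $|x-z|+|z-y|-|x-y|=\hbar^{-1}\varphi$, where $\varphi$ is uniformly smooth in $(\zeta,v,L/x_1)$, up to and including $L/x_1=0$. For fixed $\zeta_1$, the function $\varphi$ has a single critical point in $\zeta'$. This point lies on $[y,x]$, is uniformly nondegenerate, and has critical value zero. By stationary phase the integral equals
\[
G_0(x-y)\Big(\frac i{2k}\int_{[y,x]}We^S+L^{K/(2k)}O(L^{-\eps_1})\Big),
\]
and the remainder may be differentiated in the parameters. Since $We^S=2ik\,\partial_re^S$, the first term in the bracket is $1-e^{S(x)}$. The segment $[y,x]$ crosses $\supp W$ where $\chi_1=1$. Therefore $e^{S(x)}=L^{K/(2k)}(1+O(\theta^2\log L))$, again with all derivatives.
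\end{proof}

We pass from real to complex $k$ by the following observation.
\begin{itemize}
\item[$(*)$] Let $f$ be continuous on $J_6\times[0,1]$, holomorphic inside and bounded by $L^{a}$. If $|f|\le L^{a'}$ on $J_6$, then $|f|\le2L^{a'}$ on $\Omega$ for $L\ge L_0(a,a')$.
\end{itemize}
This is the two-constants theorem: seen from $\Omega$, the other three sides have harmonic measure $O(L^{-1/2})$.

\subsection{The mirror}
Lemma \ref{behrend}, after scaling by $\rho$, gives points $P_m=(0,a_m)$, $0\le m\le M$, with $|a_m|\le\rho$ and the following property. Let $e=(m,m')$ be an edge and let $\{j,j'\}\ne\{m,m'\}$. Then, after possibly exchanging $j$ and $j'$,
\begin{equation}\label{separate}
|a_j+a_{j'}-a_m-a_{m'}|\gtrsim\mathfrak d:=|a_j-a_m|+|a_{j'}-a_{m'}|\gtrsim L^{\eps_1}/\theta.
\end{equation}
Let $\psi_{jj'}(x)=|x-P_j|+|x-P_{j'}|$. Let $\chi_2$ be smooth, supported in $|v|<1$, with integral one. The mirror vanishes outside $\mathcal U$, and on $\mathcal U$ it has the form
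\[
U(x)=\chi_2(v)\sum_ef_e(\psi_e(x)),
\]
with functions $f_e$ supported in $[8L,\infty)$.

For the term indexed by $e$ we use the coordinates $t=\psi_e(x)\ge7L$ and $v$. We have $x_1=\frac t2(1+O(\theta^2))$ and $dx=\frac12(\theta x_1)^{d-1}(1+O(\theta^2))\,dt\,dv$. Both errors may be differentiated in $v$. Lemma \ref{green} and the asymptotics of $G_0$ give, for $k\in J_8$,
\begin{equation}\label{linear}
\int G(P_j,x)U(x)G(x,P_{j'})\,dx=\Gamma(k)\sum_e\int f_e(t)e^{ikt}b^e_{jj'}(t,k)\,dt.
\end{equation}
Here $\Gamma(k)=c_d\theta^{d-1}k^{d-3}L^{K/k}$ with $c_d\ne0$, and
\[
b^e_{jj'}(t,k)=\int e^{ik(\psi_{jj'}-\psi_e)}\chi_2(v)\big(1+O(L^{-\eps_1})\big)\,dv+O(L^{-\infty}).
\]
The first error may be differentiated in $v$ and $k$, and the second in $k$. In particular $b^e_e=1+O(L^{-\eps_1})$.

Now suppose that $\{j,j'\}$ is not the edge $e=(m,m')$. For $|a|\le\rho$ and fixed $t$ we have
\[
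\nabla_a|x-(0,a)|=-\theta v+2a/t+O(\theta^3),
\]
with all $v$-derivatives. Integrating in $a$ gives
\[
\psi_{jj'}-\psi_e=c(t)-\theta v\cdot(a_j+a_{j'}-a_m-a_{m'})+O(\theta^3\mathfrak d),
\]
where $c(t)$ is independent of $v$. By \eqref{separate}, each integration by parts in $v$ gains a factor $(\theta\mathfrak d)^{-1}\lesssim L^{-\eps_1}$. Thus $b^e_{jj'}=O(L^{-\infty})$ with all $k$-derivatives, uniformly in $t$.

It remains to choose the $f_e$. Put
\[
r=L^{-K/(8d)},\qquad\sigma=r^d|B(0,r)|\asymp L^{-K/4}.
\]
Write $\hat f(k)=\int f(t)e^{ikt}dt$, and let $\chi_3\in C_c^\infty(J_7)$ equal one on $J_6$. Define a function $f_e^0$ and an operator $\mathcal R_e$ by
\[
\widehat{f_e^0}=\frac{\chi_3Y_e}{\sigma\Gamma},\qquad
\widehat{\mathcal R_ef}=\chi_3\int_{7L}^\infty f(t)e^{ikt}(b^e_e-1)\,dt.
\]
The kernel of $\mathcal R_e$ is $O(L^{-\eps_1}\langle t-t'\rangle^{-j})$ for every $j$. Let $\tilde f_e=(I+\mathcal R_e)^{-1}f_e^0$. Since $|1/k-1|\le8\kappa$ on $J_7$, the Neumann series gives
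\[
|\tilde f_e(t)|\lesssim_j\sigma^{-1}L^{d-(1-8\kappa)K}\int\langle t-t'\rangle^{-j}\,d|\mathfrak m_e|(t').
\]
Here $\mathfrak m_e$ is the measure representing $Y_e$, which is supported in $[10L,\infty)$. Put $f_e=\mathbf1_{[8L,R]}\tilde f_e$. As $\mathcal K$ is compact, one finite $R$ makes $\int|f_e-\tilde f_e|\langle t\rangle^sdt=O(L^{-\infty})$ for all $Y\in\mathcal K$.

Now $U$ is compactly supported and linear in $Y$, and
\begin{equation}\label{Usize}
[U]:=\sup|x|^s|U|+\int|x|^{s-2\nu}|U|\,dx\le\sigma^{-1}L^{C-(1-8\kappa)K}\le L^{C-2K/3}.
\end{equation}
The norm of $e^{ikt}a(k)$ in $\A|_{J_6}$ is $\lesssim\langle t\rangle^s\|a\|_{C^{s+1}(J_6)}$. So \eqref{linear} yields
\begin{equation}\label{match}
\sigma\int G(P_j,x)U(x)G(x,P_{j'})\,dx=Y_{jj'}+O(L^{-\infty})
\end{equation}
in $\A|_{J_6}$, for all $j,j'$. By \eqref{crude} and $(*)$ it also holds in $\B(\Omega)$.

\subsection{The ports; proof of Proposition \ref{realize}}
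Let $g(x)=|x|^{-\nu}+|x|^{1-d}$. By Lemma \ref{green}, \eqref{crude} and $(*)$, for $k\in\Omega$ we have
\begin{align*}
|G(x,y)|&\lesssim g(x-y)&&(x,y\in\mathcal P\text{ or }x,y\in\mathcal U),\\
|G(x,y)|&\le L^{C+(1+8\kappa)K/2}|x|^{-\nu}&&(x\in\mathcal U,\ y\in\mathcal P).
\end{align*}
For real $k$, $G(x,y)$ is a sum of two terms $e^{ikt}a(k)$ with $0\le t\le|x|+|y|$, where $\|a\|_{C^{s+1}}$ obeys the same bounds. Splitting the integral at $|x-\tilde x|=|x|/2$ and using $s>d$, we also get
\[
\int g(x-\tilde x)\,|U(\tilde x)|\,|\tilde x|^{-\nu}\,d\tilde x\lesssim[U]\,|x|^{-\nu},\qquad x\in\mathcal U.
\]

Consider the series $G_U=\sum_{j\ge0}(-1)^jG(UG)^j$. For $j\ge1$ and $y,y'\in\mathcal P$, the $j$th term is an integral over points $x^1,\dots,x^j\in\mathcal U$. The norm of its integrand in $\B(\Omega)$ is bounded by the product of the above bounds, times $\sum_i|x^i|^s$, times a constant to the power $j$. In the $i$th summand we integrate from both ends of the chain towards $x^i$. This gives
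\begin{equation}\label{born}
\|G(UG)^j(y,y')\|_{\B(\Omega)}\le L^{C+(1+8\kappa)K}\,O([U])^j,\qquad j\ge1.
\end{equation}

Let $V_P=r^d\sum_m\mathbf1_{B(P_m,r)}$. We regard $G_UV_P$ as an operator on bounded $\B(\Omega)$-valued functions on these balls, and estimate its terms.
\begin{itemize}
\item The term $j=0$ has norm $\lesssim Mr^d\le L^{C-K/8}$.
\item By \eqref{Usize} and \eqref{born}, the terms $j\ge2$ have total norm at most $L^{C+16\kappa K}[U]\le L^{C-K/2}$.
\item The kernel $\sigma GUG$ is $O(L^{C+16\kappa K})$ on $\mathcal P\times\mathcal P$. It solves the Helmholtz equation in each variable, so its gradient on the balls obeys the same bound. By \eqref{match} and $16\kappa=1/(16d)$, it equals $Y_{mm'}+O(L^{C-K/(16d)})$ on $B(P_m,r)\times B(P_{m'},r)$.
\end{itemize}
Let $\pi$ take the average over each ball, and let $\iota$ turn a vector into the corresponding function that is constant on each ball. We have shown that
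\[
-G_UV_P=\iota Y\pi+\mathcal E,\qquad\|\mathcal E\|\le L^{C-K/(16d)}.
\]
Put $E=\pi(I-\mathcal E)^{-1}\iota-I$ and fix $K$ large. Then (i) holds, and $V=W+U+V_P$ satisfies \eqref{size}.

Suppose that $c=Y(I+E)c$ at some $k\in\Omega\cap\HH$, with $c\ne0$. Then $u=(I-\mathcal E)^{-1}\iota c$ is nonzero and solves $u=-G_UV_Pu$ on the balls. Use this formula to define $u$ on $\supp U$; the series converges by the estimates above. We obtain $u=-G(U+V_P)u$ on the support of $U+V_P$. Hence $-(H_W-k^2)^{-1}(U+V_P)u$ is an eigenfunction of $H_V$. This proves (ii).\qed

\subsection{Proof of Proposition \ref{bump}}
Let $F=F_1\cup\dots\cup F_M$ with thin sets $F_m$, and put $n=M+1$. Let $N_0$, $X(w)$ and $c(X)$ be as in Lemma \ref{arrow}. With a constant $N_1$ to be chosen, define
\[
\phi(k)=e^{10ikL}L^{N_1\vartheta(k)},\qquad\vartheta(k)=\frac{10i\kappa}{k-1+i\kappa}-2.
\]
Since $\vartheta\in\A_+$, we have $\phi\in e^{10ikL}\A_+$, with polynomially bounded norm. Moreover $\re\vartheta\ge2$ on $\Omega'=J_1\times[0,3/L]$, and $|\phi|\le1/4$ on $\Omega\setminus\Omega_0$, where $\Omega_0=J_4\times[0,L^{-1/2}]$.

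\emph{Step 1: The unperturbed problem.} We have $\|1/\phi\|_{\B(\Omega')}\le L^{C-2N_1}$, with $C$ independent of $N_1$. Apply Lemma \ref{cousin} to $1/\phi$ and the rectangles $J_{1/2}\times[0,2/L]\subset\Omega'$. For $\mathsf D$ take the function that Lemma \ref{smooth} associates with $F_m$. We obtain $\eta_m\in\A_+$ with $\phi\eta_m=1$ on $F_m$ and $\|\eta_m\|\le L^{C-2N_1}$.

Define $w^0\in\A_+^n$ by the polynomial identity $\prod_m(1-\lambda\eta_m)=1+\sum_jw^0_j\lambda^j$. Fix $N_1$ so large that $\|w^0\|\le\frac12L^{-N_0}$. For $\Theta\in\B(\Omega)^n$ put
\[
\Lambda\Theta=\Big(\sum_{j=1}^n\Theta_j\phi^j\Big)\Big|_F\in\C^F.
\]
By construction $1+\Lambda w^0=0$.

\emph{Step 2: Interpolation.} Let $\mathsf C$ be the $n\times n$ matrix with first row $-w^0$, with ones just below the diagonal, and with zeros elsewhere. Put $\mathsf D=I-\phi\mathsf C$. On $\Omega\setminus\Omega_0$ the inverse of $\mathsf D$ has operator norm at most $2$. On $F$ the matrix $\mathsf D$ annihilates $(\phi,\dots,\phi^n)^T$. By Lemma \ref{cousin} there is $N_2=N_2(d)$ with the following property: for each $\Theta\in\B(\Omega)^n$ there is $w\in\A_+^n$ with $\Lambda w=\Lambda\Theta$ and $\|w\|\le L^{N_2}\|\Theta\|$.

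Give the finite-dimensional space $\Lambda\A_+^n$ the quotient norm. Then $\|\Lambda\Theta\|\le L^{N_2}\|\Theta\|$. There is a continuous right inverse $b\mapsto w(b)\in\A_+^n$ of $\Lambda$ with $\|w(b)\|\le2\|b\|$. To obtain it, patch local affine right inverses on the unit sphere by a partition of unity, and extend homogeneously.

\emph{Step 3: The fixed point.} For $\|b\|\le\frac14L^{-N_0}$ put $Y=\phi X(w^0+w(b))$. These arrow matrices form a compact set. Choose $N=N(d)>2N_0+N_2$ with $\|Y\|\le L^N$, and let $V$ and $E$ be given by Proposition \ref{realize}. By Lemma \ref{arrow},
\[
\Theta(b)=c\big(X(w^0+w(b))(I+E)\big)-w^0-w(b)
\]
satisfies $\|\Theta(b)\|\le L^{N_0-N}$. So $b\mapsto-\Lambda\Theta(b)$ maps the ball $\|b\|\le\frac14L^{-N_0}$ continuously into itself. By Brouwer's theorem it has a fixed point. For this $b$,
\[
\det(I-Y(I+E))\big|_F=1+\Lambda w^0+b+\Lambda\Theta(b)=0.
\]
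Proposition \ref{realize} (ii) completes the proof.\qed

\section{Technical tools}

\subsection{Holomorphic functions}
The first lemma is a quantitative form of a construction of Carleson \cite{Car} and Taylor--Williams \cite{TW}.

\begin{lemma}\label{smooth}
Let $L\ge2$ and let $F\subset[0,2]\times(0,1/L]$ be $1/L$-thin. There is $\mathsf D\in\A_+$ that vanishes on $F$, has $\|\mathsf D\|\le L^C$, and satisfies $|\mathsf D(k)|\gtrsim1$ for $k\in\overline\HH$ with $\dist(k,F)\ge1/L$. The constants depend only on $d$.
\end{lemma}

\begin{proof}
Dilate by $L$, so that $F$ is $1$-thin. Set
\[
\mathsf D=Be^{-Ah},\qquad B(k)=\prod_{\zeta\in F}\frac{k-\zeta}{k-\overline\zeta},\qquad
h(k)=\sum_{I\in\T(F),\,|I|\le1}\frac{i|I|}{k-\overline{k_I}}.
\]
Every term of $h$ has positive real part. For $t\in\R$ let $\varrho=\min(1,\dist(t,F))$. If $\varrho<1$, then each dyadic length between $\varrho$ and $1$ contributes a term with $|t-k_I|\lesssim|I|$. Hence $\re h(t)\ge c\log(1/\varrho)$.

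All intervals in the sum satisfy $|t-k_I|\gtrsim\varrho$. By thinness, the $j$th derivatives of $\log B$ and $h$ are $O(\varrho^{-j-1})$ for $j\ge1$. So $|\mathsf D^{(j)}(t)|\lesssim\varrho^{cA-2j}$, which is bounded for $j\le s+1$ if $A$ is large. For $|t|\ge4L$, the function $\mathsf D-1$ and its derivatives are $O(L/|t|)$. Thus $\|\mathsf D-1\|_{H^{s+1}}\le L^C$, and such a bound survives undoing the dilation.

Finally, if $\dist(x+iy,F)\ge1$, then thinness gives
\[
-\log|\mathsf D(x+iy)|\lesssim\sum_{m\in\Z}\frac{1+y}{(1+y+|x-m|)^2}\lesssim1.\qedhere
\]
\end{proof}

\begin{lemma}\label{cousin}
Let $L\ge2$. Let $\Omega_0\subset\Omega$ be rectangles in $\{|k|\le3\}$, based on $\R$, with $\dist(\Omega_0,\HH\setminus\Omega)\ge1/L$. Let $n\le L^a$, and let $\mathsf D$ be an $n\times n$ matrix over $\A_+$ with $\|\mathsf D\|\le L^a$ and $\|\mathsf D(k)^{-1}\|\le L^a$ on $\Omega\setminus\Omega_0$. Then for each row vector $\Theta\in\B(\Omega)^n$ there is $w\in\A_+^n$ such that $\|w\|\le L^{C(a,d)}\|\Theta\|$ and $\Theta-w=\xi\mathsf D$ on $\Omega_0$, with a continuous row vector $\xi$.
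\end{lemma}

\begin{proof}
Let $\|\Theta\|=1$. Choose a cutoff $\chi$ on $\overline\HH$, smooth at scale $1/L$, equal to one on $\Omega_0$ and supported within $1/(2L)$ of it. On $\supp\chi$ the $x$-derivatives of $\Theta$ of order at most $s$ are $O(L^C)$. To see this, subtract the Poisson integral of an extension of the boundary values to an element of $\A$, and reflect the remaining harmonic function across $\R$.

Thus $\omega=(\overline\partial\chi)\Theta\mathsf D^{-1}$ satisfies $\|\omega(\cdot+iy)\|_{H^s}\le L^C$ for all $y>0$. Let $\xi=(\pi k)^{-1}*(\mathbf1_\HH\,\omega)$. This function is continuous and bounded. On $\R$ it equals $\int_{-\infty}^0e^{ikt}f(t)\,dt$, where
\[
|f(t)|\lesssim\int_0^3e^{-|t|y}\Big|\int e^{-itx}\omega(x+iy)\,dx\Big|\,dy.
\]
By the Cauchy--Schwarz inequality and Plancherel's theorem, $\int|f|\langle t\rangle^sdt\lesssim L^C\int_0^3y^{-1/2}dy$. The function $w=\chi\Theta-\xi\mathsf D$ is holomorphic and bounded in $\HH$, and its boundary values have norm $O(L^C)$ in $\A$. It has the required properties.
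\end{proof}

\subsection{Arrow matrices}
For an $n\times n$ matrix $X$ define $c(X)=(c_1,\dots,c_n)$ by $\det(I-\lambda X)=1+\sum_jc_j\lambda^j$.

\begin{lemma}\label{arrow}
There is $N_0=N_0(d)$ such that the following holds for large $L$, $2\le M\le L^{d-1}$ and $n=M+1$. For $w\in\A_+^n$ with $\|w\|\le L^{-N_0}$ there is an arrow matrix $X(w)$ over $\A_+$, continuous in $w$ and with entries of norm at most $2$, such that
\[
\|c(X(w)(I+E))-w\|\le L^{N_0}\|E\|
\]
for every matrix $E$ over $\B(\Omega)$ with $\|E\|\le L^{-N_0}$.
\end{lemma}

\begin{proof}
Let $\omega=e^{2\pi i/M}$. For $1\le m\le M$ put
\[
X_{00}=-w_1,\qquad X_{mm}=\omega^m,\qquad
X_{0m}=X_{m0}=\frac{i\omega^m}{\sqrt M}\Big(1+\sum_jw_j\omega^{-jm}\Big)^{1/2}.
\]
Then
\[
\det(\lambda-X)=(\lambda+w_1)(\lambda^M-1)-\sum_mX_{0m}^2\frac{\lambda^M-1}{\lambda-\omega^m}.
\]
This polynomial has the same two leading coefficients as $\lambda^n+\sum_jw_j\lambda^{n-j}$, and the same values at the $M$ points $\omega^m$. Hence $c(X(w))=w$.

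On the circle $|\lambda|=1+1/M$, the Schur complement formula gives $\|(\lambda-X(0))^{-1}\|\le M^C$, and $|\det(\lambda-X(0))|=|\lambda|^n\lesssim1$. So $\det(\lambda-X)$ is bounded on this circle for all scalar matrices $X$ in a polydisc of radius $M^{-C}$ about $X(0)$. The coefficients $c_j(X)$ are then bounded on that polydisc. Cauchy's estimates for their Taylor coefficients show that $c$ is Lipschitz with constant $M^{C'}$ on the ball of radius $M^{-C'}$ about $X(0)$, over any commutative unital Banach algebra. The lemma follows.
\end{proof}

\subsection{Progression-free sets}
We iterate Behrend's set \cite{Beh} in a self-similar way; for this device see also \cite{Sh}.

\begin{lemma}\label{behrend}
Let $\eps_1>0$ and $M\le L^{d-1}$. There are points $a_0,\dots,a_M$ in the unit ball of $\R^{d-1}$, with mutual distances $\gtrsim M^{-1/(d-1)}L^{-\eps_1}$, that have the following property. For every edge $(m,m')$ and all $j,j'$, after possibly exchanging $j$ and $j'$,
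\[
|a_j+a_{j'}-a_m-a_{m'}|\gtrsim|a_j-a_m|+|a_{j'}-a_{m'}|.
\]
The constants depend only on $d$ and $\eps_1$.
\end{lemma}

\begin{proof}
By Behrend's theorem there are an integer $b\ge10$ and a set $B\subset\Z\cap[0,b/10]$ without three-term progressions such that $\#B\ge b^{1/(1+\eps_1)}$. Let $l$ be minimal with $(\#B)^{l(d-1)}\ge M$. Choose $a_1,\dots,a_M$ distinct and of the form $\sum_{i=1}^lb^{-i}\beta_i$, with digits $\beta_i\in B^{d-1}$. These points lie in $[0,1/9]^{d-1}$, and their distances are $\gtrsim b^{-l}\gtrsim M^{-1/(d-1)}L^{-\eps_1}$. Put $a_0=(1,0,\dots,0)$.

If the index $0$ occurs a different number of times in $(j,j')$ and in $(m,m')$, the left side of the inequality is at least $7/9$. If it occurs equally often and at least once, the inequality is trivial. In the remaining case $m=m'$ and no index is zero. We may assume that $a_j,a_{j'},a_m$ are not all equal; let $i$ be the first place where their digits are not all equal. Since $B$ has no progressions, this place contributes at least $b^{-i}$ to some coordinate of $a_j+a_{j'}-2a_m$. The later places contribute at most $b^{-i}/4$. The right side is $O(b^{1-i})$. Dividing all points by $\sqrt d$ finishes the proof.
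\end{proof}

\begin{thebibliography}{99}
\bibitem{Beh} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. USA} 32 (1946).
\bibitem{B} S. B\"ogli, Schr\"odinger operator with non-zero accumulation points of complex eigenvalues, \emph{Comm. Math. Phys.} 352 (2017).
\bibitem{BC} S. B\"ogli and J.-C. Cuenin, Counterexample to the Laptev--Safronov conjecture, \emph{Comm. Math. Phys.} 398 (2023).
\bibitem{BP} S. B\"ogli and S. Petpradittha, Optimal Lieb--Thirring type inequalities for Schr\"odinger and Jacobi operators with complex potentials, arXiv:2510.02288.
\bibitem{BPS} S. B\"ogli, S. Petpradittha and F. \v Stampach, On Lieb--Thirring inequalities for multidimensional Schr\"odinger operators with complex potentials, arXiv:2510.02192.
\bibitem{BS} S. B\"ogli and F. \v Stampach, On Lieb--Thirring inequalities for one-dimensional non-self-adjoint Jacobi and Schr\"odinger operators, \emph{J. Spectr. Theory} 11 (2021).
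\bibitem{BGK} A. Borichev, L. Golinskii and S. Kupin, A Blaschke-type condition and its application to complex Jacobi matrices, \emph{Bull. Lond. Math. Soc.} 41 (2009).
\bibitem{Car} L. Carleson, Sets of uniqueness for functions regular in the unit circle, \emph{Acta Math.} 87 (1952).
\bibitem{CW} D. Coppersmith and S. Winograd, Matrix multiplication via arithmetic progressions, \emph{J. Symbolic Comput.} 9 (1990).
\bibitem{C} J.-C. Cuenin, Schr\"odinger operators with complex sparse potentials, \emph{Comm. Math. Phys.} 392 (2022); arXiv:2102.12706.
\bibitem{CF} J.-C. Cuenin and R. L. Frank, Open problem: Violation of locality for Schr\"odinger operators with complex potentials, arXiv:2409.11285.
\bibitem{DHK} M. Demuth, M. Hansmann and G. Katriel, On the discrete spectrum of non-selfadjoint operators, \emph{J. Funct. Anal.} 257 (2009).
\bibitem{F1} R. L. Frank, Eigenvalue bounds for Schr\"odinger operators with complex potentials, \emph{Bull. Lond. Math. Soc.} 43 (2011).
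\bibitem{F3} R. L. Frank, Eigenvalue bounds for Schr\"odinger operators with complex potentials. III, \emph{Trans. Amer. Math. Soc.} 370 (2018); arXiv:1510.03411.
\bibitem{FLLS} R. L. Frank, A. Laptev, E. H. Lieb and R. Seiringer, Lieb--Thirring inequalities for Schr\"odinger operators with complex-valued potentials, \emph{Lett. Math. Phys.} 77 (2006).
\bibitem{FS} R. L. Frank and J. Sabin, Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates, \emph{Amer. J. Math.} 139 (2017).
\bibitem{HK} W. K. Hayman and B. Korenblum, A critical growth rate for functions regular in a disk, \emph{Michigan Math. J.} 27 (1980).
\bibitem{K} B. Korenblum, An extension of the Nevanlinna theory, \emph{Acta Math.} 135 (1975).
\bibitem{Sh} P. Shmerkin, Salem sets with no arithmetic progressions, arXiv:1510.07596.
\bibitem{Si} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., Amer. Math. Soc., 2005.
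\bibitem{TW} B. A. Taylor and D. L. Williams, Zeros of Lipschitz functions analytic in the unit disc, \emph{Michigan Math. J.} 18 (1971).
\end{thebibliography}

\end{document}
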